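\documentclass{amsart}
\usepackage{amssymb}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\HH{\mathbb H}
\def\RP{\mathbb{RP}}
\def\Def{\mathfrak B}
\def\Tcal{\mathcal T}
\def\Jcal{\mathcal J}
\def\PGL{\operatorname{PGL}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\Hom{\operatorname{Hom}}
\def\Bend{\operatorname{Bend}}
\def\Sol{\operatorname{Sol}}
\def\dev{\operatorname{dev}}
\def\diag{\operatorname{diag}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Universality of convex projective deformation spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that deformation spaces of properly convex real projective structures obey Murphy's law. Up to a Euclidean factor, every real algebraic set defined over the algebraic numbers is a union of components of the deformation space of a closed hyperbolic $4$--orbifold. The same holds, up to homeomorphism, for closed $7$--manifolds. In particular every connected finite complex is homotopy equivalent to a component. Arbitrary singularities occur arbitrarily close to a hyperbolic structure.
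\end{abstract}

\maketitle

An open set $\Omega\subset\RP^n$ is {\em properly convex} if it is a bounded convex subset of an affine patch, and {\em strictly convex} if also its frontier contains no segment. A subgroup of $\PGL(n+1,\RR)$ {\em divides} $\Omega$ if it preserves $\Omega$ and acts on it properly discontinuously with compact quotient. The {\em deformation space} $\Def(M)$ of a closed $n$--orbifold $M$ is the space of conjugacy classes of faithful representations $\pi_1M\to\PGL(n+1,\RR)$ whose image divides a properly convex set.

Koszul \cite{Kos} proved that these representations form an open set, and Cooper, Long and Tillmann \cite{CLT} extended this to manifolds with generalized cusps. Benoist \cite{BenIII} proved that they form a closed set if every finite index subgroup of $\pi_1M$ has trivial center. In that case $\Def(M)$ is a union of components of a real character variety, and these components contain only discrete faithful representations.

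For a closed orientable surface of genus $g\ge2$ the deformation space is a cell of dimension $16g-16$, by Goldman \cite{Gol}. It is a cell for every closed hyperbolic $2$--orbifold, by Choi and Goldman \cite{CG}. One would like to know what replaces this theorem in higher dimensions. This paper shows that, already in dimension $4$, discreteness and convexity put essentially no restriction on the shape of a component.

\begin{definition}
A {\em basic set} is a subset of $\RR^m$ defined by finitely many equations $f_i=0$ and strict inequalities $g_j>0$, where $f_i$ and $g_j$ are polynomials whose coefficients are real algebraic numbers. It is {\em algebraic} if there are no inequalities.
\end{definition}

A homeomorphism is called an {\em isomorphism} if it, and its inverse, are locally restrictions of real analytic maps. On $\Def(M)$ this refers to the matrices of a set of generators of $\pi_1M$.

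\begin{theorem}\label{main}
Suppose $X$ is a basic set. Then there are a closed hyperbolic $4$--orbifold $M$ and $k\ge0$ such that $X\times\RR^k$ is isomorphic to a union of connected components of $\Def(M)$.
\end{theorem}

Since $\pi_1M$ is word hyperbolic, all these structures are strictly convex, by Benoist \cite{BenI}. The orbifolds are all finite covers of a single reflection orbifold. The components we construct do not contain the hyperbolic structure, but the component that does contain it is no better locally.

\begin{theorem}\label{sing}
Suppose $x$ is a point of an algebraic set $X$. Then there are a closed hyperbolic $4$--orbifold $M$, an integer $k$, and a path $\rho_s$ in $\Def(M)$ such that $\rho_0$ is the hyperbolic structure, and for all $s>0$ the germ of $\Def(M)$ at $\rho_s$ is isomorphic to the germ of $X\times\RR^k$ at $(x,0)$.
\end{theorem}

Torsion can be removed at the cost of three more dimensions.

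\begin{theorem}\label{mfd}
Suppose $X$ is a basic set. Then there are a closed properly convex $7$--manifold $N$ and $k\ge0$ such that $X\times\RR^k$ is homeomorphic to a union of connected components of $\Def(N)$.
\end{theorem}

\begin{corollary}\label{homotopy}
Every connected finite simplicial complex is homotopy equivalent to a component of the deformation space of a closed hyperbolic $4$--orbifold, and also to one for a closed $7$--manifold. In particular every finitely presented group is the fundamental group of such a component.
\end{corollary}

The domains in (\ref{mfd}) are joins, so they are not strictly convex. We do not know whether (\ref{main}) holds for closed hyperbolic manifolds, or in dimension $3$.

The idea of the proof is as follows. It is easy to write down deformations of a hyperbolic orbifold by bending along hypersurfaces. The difficulty is to know that there are no others, since unknown deformations could smooth a singularity or fill in a hole. We therefore use an orbifold made of pieces that cannot be deformed at all.

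Tile the hyperbolic plane by equilateral triangles with angles $\pi/4$. Over each triangle there is a compact polytope in $\HH^4$ with three {\em walls}, one over each side, and five {\em mirrors}. The Coxeter diagram of the five mirrors is a tree, which makes the group they generate projectively rigid. Given a $2$--orbifold $\Sigma$ tiled by these triangles, we assemble the polytopes in the same pattern to get a closed $4$--orbifold $M$. Every convex structure on $M$ is then obtained by bending along the walls. So $\Def(M)$ is described by one positive number for each edge of $\Sigma$, and one equation in $2\times2$ matrices for each vertex.

These equations can be made to compute. A straight line of edges carries a number from one place to another. A cone point of order two, or a corner, forces the edges that meet it to be unbent. One kind of vertex adds or copies the numbers that arrive there, and another imposes a quadratic relation. From these we build addition and multiplication.

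Section \ref{lattice} describes the lattice. Section \ref{bending} shows that every solution of the vertex equations gives a convex structure, however large the bending is. Section \ref{rigidity} proves the converse, and so computes the whole deformation space (\ref{param}). Section \ref{closing} solves the vertex equation in four cases, and section \ref{wiring} uses them to build circuits. Section \ref{arithmetic} proves (\ref{main}) and (\ref{sing}), and section \ref{manifolds} proves (\ref{mfd}). A reader who accepts (\ref{param}) needs only $2\times2$ matrices and hyperbolic surfaces for sections \ref{closing} to \ref{arithmetic}.

Bending of projective structures is due to Johnson and Millson \cite{JM}, who also found singular points in deformation spaces. Cooper, Long and Thistlethwaite \cite{CLTh} computed many examples in dimension $3$. For reflection orbifolds, Marquis \cite{Mar} found deformation spaces that are disconnected unions of cells, and Choi, Lee and Marquis \cite{CLM} found a circle. The use of Cartan matrices in section \ref{rigidity} follows Vinberg \cite{Vin}. Bending along several walls that meet in codimension two, subject to a closing condition, appears in Kapovich \cite{Kap}, Blayac and Viaggi \cite{BV}, and Monroe \cite{Mon}.

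Universality theorems go back to Mn\"ev \cite{Mnev}, and the name Murphy's law is from Vakil \cite{Vak}. The closest earlier results are those of Kapovich and Millson \cite{KM1,KM2}, who realized arbitrary singularities in representation varieties of Artin groups and of $3$--manifold groups. We borrow the general plan of reducing polynomials to elementary operations. Those theorems do not concern components of discrete faithful representations, and we know of no earlier universality theorem that does.

\section{A Lattice in Dimension Four}\label{lattice}

Let $V=U\oplus W$ be the orthogonal sum of a Euclidean plane $U$ and a Minkowski space $W$ of signature $(2,1)$. Write $q(\xi)=\ip\xi\xi$, and let $\HH^2\subset W$ and $\HH^4\subset V$ be the upper sheets of $q=-1$.

Let $\Tcal$ be the tiling of $\HH^2$ by equilateral triangles with angles $\pi/4$. Its full symmetry group $G_0$ is the $(2,3,8)$ reflection group, and we let it act trivially on $U$. Adjacent vertices satisfy $\ip p{p'}=-\lambda$ where $\lambda=1+\sqrt2$. If two triangles share an edge, their remaining vertices are called {\em opposite}. Opposite vertices subtend a right angle at a common neighbor, so $\ip p{p'}=-\lambda^2$. Non-adjacent vertices have disjoint open stars, so they are at least this far apart.

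Choose unit vectors $v_1,v_2\in U$ with $\ip{v_1}{v_2}=-\cos(\pi/8)$. Define $h\in U$ by $\ip h{v_1}=-1/2$ and $\ip h{v_2}=0$. Then
$$K:=\ip hh=1+1/\sqrt2.$$
Set $\kappa=\sqrt{K-1}$, so $K=\kappa^2\lambda$. For each vertex $p$ define the unit vector
$$v_p=h+\kappa p.$$
For distinct vertices $\ip{v_p}{v_{p'}}$ is $0$ if they are adjacent, is $-\lambda$ if they are opposite, and is at most $-\lambda$ whenever they are not adjacent.

Let $R$ be the group generated by the reflections $s_1,s_2,s_p$ in the vectors $v_1,v_2,v_p$. Let $D\subset\HH^4$ be the set where the inner product with each of these vectors is non-positive.

\begin{lemma}\label{domain}
The polyhedron $D$ is a fundamental domain for $R$, and $R$ is the Coxeter group with relations
$$(s_1s_2)^8=(s_1s_p)^3=(s_2s_p)^2=1,\qquad (s_ps_{p'})^2=1\ \text{ for $p,p'$ adjacent}.$$
Moreover
\begin{itemize}
\item[(1)] $G_0$ acts cocompactly on $D$;
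\item[(2)] if $u+w\in D$ is fixed by $s_p$, where $u\in U$ and $w\in W$, then $p$ is a vertex of every triangle that meets the ray through $w$.
\end{itemize}
\end{lemma}

\begin{proof}
The mirrors form a locally finite family, and two of them either are disjoint or meet at the angle given by the relations. So the first statement is Poincar\'e's theorem.

Suppose $u+w\in D$ and put $|w|=\sqrt{-q(w)}$. The inequality given by $v_p$ is
$$\ip uh\le\kappa|w|\cosh d(w/|w|,p).$$
If it is an equality, then $p$ is a vertex nearest to $w/|w|$. The Voronoi cell of $p$ lies in the open star of $p$, which gives (2).

For a nearest vertex $\cosh^2d\le(1+2\lambda)/3$, the value at the center of a triangle. The vector $u$ lies in a sector of angle $\pi/8$ that has $h$ on one side, so $\ip uh\ge|u|\sqrt K\cos(\pi/8)$. Hence
$$\frac{|u|^2}{|w|^2}\le\frac{\kappa^2(1+2\lambda)}{3K\cos^2(\pi/8)}=\frac{2\sqrt2}3<1.$$
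Thus $D$ is within a bounded distance of $\HH^2$, which gives (1).
\end{proof}

\begin{definition}
If $G\le G_0$ has finite index, then $\Gamma_G=R\rtimes G$ and $M_G=\HH^4/\Gamma_G$.
\end{definition}

By (\ref{domain}) $M_G$ is a closed hyperbolic orbifold that covers $M_{G_0}$. The group $\Gamma_{G_0}$ is the reflection group whose diagram is a line with labels $8,3,4,3,8$. It is in the list of Esselmann \cite{Ess}.

\section{Bending and Convexity}\label{bending}

Suppose $\Delta,\Delta'$ are adjacent triangles, and $n\in W$ is a unit normal to their common edge. For $\mu\ne0$ let $B_n(\mu)\in\GL(V)$ multiply $n$ by $\mu$ and fix $n^\perp$ pointwise. It commutes with $s_1$ and $s_2$, and with $s_p$ if $p$ is an endpoint of the edge.

\begin{definition}
A {\em bending function} for $G$ is a $G$--invariant function $\mu$, from ordered pairs of adjacent triangles to $(0,\infty)$, with the following two properties. First, $\mu(\Delta',\Delta)=1/\mu(\Delta,\Delta')$. Second, set $B(\Delta,\Delta')=B_n(\mu(\Delta,\Delta'))$. Then for the eight triangles in order around any vertex the {\em closing equation} holds:
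$$B(\Delta_1,\Delta_2)B(\Delta_2,\Delta_3)\cdots B(\Delta_8,\Delta_1)=1.$$
The set of bending functions is $\Bend(G)$.
\end{definition}

There are finitely many $G$--orbits of edges, so $\Bend(G)$ is a basic set.

Fix a base triangle $\Delta_0$. Given $\mu\in\Bend(G)$, the closing equations imply there are unique $L_\Delta\in\GL(V)$ with $L_{\Delta_0}=1$ and $L_{\Delta'}=L_\Delta B(\Delta,\Delta')$ for adjacent triangles. For $g\in G$ define
$$\rho_\mu(g)=L_{g\Delta_0}\,g,\qquad \rho_\mu(s_i)=s_i\ \ (i=1,2),\qquad\rho_\mu(s_p)=L_\Delta s_pL_\Delta^{-1},$$
where $\Delta$ is any triangle containing $p$. The choice of $\Delta$ does not matter. Invariance of $\mu$ gives
\begin{equation}\label{equiv}
L_{g\Delta}=\rho_\mu(g)L_\Delta g^{-1}.
\end{equation}
Hence $\rho_\mu$ is a homomorphism on $G$, and $\rho_\mu(g)$ conjugates $\rho_\mu(s_p)$ to $\rho_\mu(s_{gp})$. Each relation of $R$ involves only vertices of a single triangle. So $\rho_\mu$ defines a homomorphism $\Gamma_G\to\GL(V)$. When $\mu=1$ it is the inclusion.

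We use the following criterion. The {\em tautological bundle} of a simply connected projective $n$--manifold is the affine manifold obtained by pulling back $\RR^{n+1}\setminus0\to S^n$ with a developing map. A {\em flow function} on it is a function with $\psi(s\xi)=\psi(\xi)-\log s$ for $s>0$.

\begin{theorem}[{\cite[(3.4)]{CLT}}, after Koszul]\label{koszul}
If there is a smooth flow function whose Hessian is a complete Riemannian metric, then the developing map is a diffeomorphism onto a properly convex set.
\end{theorem}

\begin{proposition}[bending is convex]\label{convex}
For every $\mu\in\Bend(G)$ the projectivization of $\rho_\mu$ is faithful, and its image divides a properly convex set.
\end{proposition}

\begin{proof}
Let $C_\Delta=U+\RR_+\Delta$. Define $F:U+\RR_+\HH^2\to V$ to be $L_\Delta$ on $C_\Delta$. This is well defined and continuous, since $B(\Delta,\Delta')$ fixes the wall $C_\Delta\cap C_{\Delta'}$.

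{\bf Claim 1.} $F$ is a local homeomorphism.

Over the interior of an edge this holds because $\mu>0$. Over a vertex $p$, after composing with a linear map, $F$ is the product of the identity on $U+\RR p$ and a piecewise linear map of the plane $W\cap p^\perp$. The latter preserves orientation on each of eight sectors, so it induces a covering of the circle of rays. Two adjacent sectors lie in the open half-plane of vectors that make an acute angle with their common ray. Bending along that ray preserves the half-plane. So the image of two adjacent sectors has angle less than $\pi$, and the total angle is less than $4\pi$. Hence the covering has degree one, proving claim 1.

Let $\widehat D$ be the cone over $D$. For $\gamma\in R$ and $\xi\in\widehat D$ set
$$\dev(\gamma\xi)=\rho_\mu(\gamma)F(\xi).$$
The stabilizer of $\xi$ in $R$ is generated by those $s_1,s_2,s_p$ that fix $\xi$. If $s$ is one of these, then $F\circ s=\rho_\mu(s)\circ F$ near $\xi$. This is clear for $s_1$ and $s_2$. For $s_p$ it follows from (\ref{domain})(2), because $s_p$ preserves each wall that contains $\xi$, and preserves its sides.

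Thus $\dev$ is well defined on the cone $\RR_+\HH^4$, and equals $F$ on a neighborhood of $\widehat D$. By equation (\ref{equiv}) it is $\Gamma_G$--equivariant. So it is the developing map of a new $\Gamma_G$--invariant projective structure on $\HH^4$, with tautological bundle $\RR_+\HH^4$.

The function $\psi=-\frac12\log(-q)$ is a $\Gamma_G$--invariant flow function. Where $q(\xi)=-1$, its Hessian in the original linear structure is $q(\eta)+2\ip\xi\eta^2$, which is positive definite. So in the new charts $\psi$ is piecewise smooth, with positive definite Hessian on each closed piece. Moreover
$$q\circ B_n(\mu)^{-1}-q=(\mu^{-2}-1)\ip{\,\cdot\,}n^2$$
vanishes to second order on the wall. Hence $\psi$ is $C^1$ in the new charts.

{\bf Claim 2.} There is a smooth flow function with positive definite Hessian that is invariant under a subgroup of finite index.

Let $\Gamma_1\le\Gamma_G$ be torsion-free of finite index. Take a finite partition of unity $\chi_i$ on the closed projective manifold $\HH^4/\Gamma_1$, supported in charts. Over the $i$th chart use linear coordinates $(s,y)\in\RR_+\times\RR^4$. Let $\psi_i$ be the average of $\psi$ over the linear maps $(s,y)\mapsto(s,y+sv)$, with respect to a smooth density supported on $|v|\le\delta$. This is a smooth flow function.

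We estimate over the support of $\chi_i$, in a metric that is invariant under $\Gamma_1$ and scaling. Since $\psi$ is $C^1$, the Hessian of $\psi_i$ has a positive lower bound that is independent of small $\delta$, and $\psi_i\to\psi$ in $C^1$ as $\delta\to0$. The Hessian of $\sum\chi_i\psi_i$ differs from $\sum\chi_iD^2\psi_i$ by terms involving only $\psi_i-\psi$ and its first derivative. So it is positive definite for small $\delta$, proving claim 2.

The resulting metric is complete, because $\Gamma_1\times\RR_+$ acts cocompactly by isometries. By (\ref{koszul}) $\dev$ gives an equivariant homeomorphism from $\HH^4$ onto a properly convex set.
\end{proof}

\section{Rigidity of the Pieces}\label{rigidity}

\begin{theorem}[every deformation is a bending]\label{param}
The map $\mu\mapsto[\rho_\mu]$ is an isomorphism $\Bend(G)\to\Def(M_G)$.
\end{theorem}

\begin{proof}
Suppose $\rho$ is faithful and its image divides $\Omega$. Lift it to a representation $\Gamma_G\to\SL_\pm(5,\RR)$ that preserves a properly convex cone $C$ over $\Omega$.

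{\bf Claim 1.} Each of $s_1,s_2,s_p$ acts as a reflection.

Let $s$ be one of them. The fixed set of $\rho(s)$ in $\Omega$ is a non-empty linear section. Since the action on $\Omega$ is proper and cocompact, the centralizer of $s$ acts cocompactly on this section. It also acts cocompactly on a hyperplane of $\HH^4$. Comparing virtual cohomological dimensions shows the section has dimension $3$, proving claim 1.

Write $\rho(s_i)=1-2\,\hat v_i\otimes\alpha_i$ with $\alpha_i(\hat v_i)=1$, where the index is $1$, $2$ or a vertex. The pair $(\hat v_i,\alpha_i)$ is determined up to replacing it by $(c\hat v_i,\alpha_i/c)$. If two distinct reflections commute, then $\alpha_i(\hat v_j)=\alpha_j(\hat v_i)=0$. If their product has order $m\ge3$, then $\alpha_i(\hat v_j)\alpha_j(\hat v_i)=\cos^2(l\pi/m)$ with $l$ coprime to $m$. So, having chosen $\hat v_1$, there is a unique way to scale the other pairs so that
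$$\alpha_1(\hat v_2)=\alpha_2(\hat v_1)=-\cos(l\pi/8),\qquad\alpha_1(\hat v_p)=\alpha_p(\hat v_1)=-1/2,$$
where $l=1$ or $3$.

If $l=3$, then the symmetric matrix $(\alpha_i(\hat v_j))$ for $i,j\in\{1,2,p\}$ is positive definite. Then the three reflections lie in a compact group. This is impossible, because they generate an infinite discrete group. Thus $l=1$.

Identify the span of $\hat v_1,\hat v_2$ with $U$ by $\hat v_i=v_i$. It has the complement $W'=\ker\alpha_1\cap\ker\alpha_2$. In this splitting
$$\hat v_p=h+\kappa\hat p,\qquad\alpha_p=\ip h{\,\cdot\,}+\kappa p^*,$$
for some $\hat p\in W'$ and some linear form $p^*$ on $W'$. The equations $\alpha_p(\hat v_p)=1$, and $\alpha_p(\hat v_{p'})=0$ for adjacent vertices, say that
$$p^*(\hat p')=\ip p{p'}\qquad\text{whenever $p,p'$ are equal or adjacent.}$$
The Gram matrix of a triangle $\Delta$ is non-singular. So there is a unique isomorphism $L_\Delta:V\to U\oplus W'$ that is the identity on $U$ and sends $p$ to $\hat p$ for each vertex of $\Delta$. It carries $\ip p{\,\cdot\,}$ to $p^*$. Hence $\rho(s_p)=L_\Delta s_pL_\Delta^{-1}$ for these vertices. After conjugating $\rho$ we may assume $L_{\Delta_0}=1$.

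If $\Delta,\Delta'$ are adjacent, then $L_\Delta^{-1}L_{\Delta'}$ fixes $U$ and the two common vertices, and preserves the inner product with each of these vectors. Therefore it equals $B_n(\mu)$ for some non-zero real $\mu=\mu(\Delta,\Delta')$. These numbers satisfy the closing equations by construction.

{\bf Claim 2.} $\mu>0$.

Let $p\in\Delta$ and $p'\in\Delta'$ be the opposite vertices. Write $v_p=m+bn$ and $v_{p'}=m-bn$ with $m\perp n$. Since $1-2b^2=\ip{v_p}{v_{p'}}=-\lambda$, we have $b^2=K$ and $q(m)=-\kappa^2$. Hence
$$P:=\alpha_p(\hat v_{p'})\alpha_{p'}(\hat v_p)=(\kappa^2+K\mu)(\kappa^2+K/\mu).$$
If $\mu=-1$ then $\rho(s_p)=\rho(s_{p'})$, which contradicts faithfulness.

For any other negative $\mu$ we have $P<(K-\kappa^2)^2=1$. Then the plane spanned by $\hat v_p,\hat v_{p'}$ is complementary to the common fixed space of the two reflections. On this plane $\gamma=\rho(s_ps_{p'})$ has determinant $1$ and trace $4P-2<2$. The group generated by $\gamma$ is infinite and discrete, so it is unbounded, and the trace is at most $-2$. But then, for generic $\xi\in C$, the rays through $\gamma^{2j}\xi$ and $\gamma^{2j+1}\xi$ converge to opposite rays. This is impossible since the closure of $C$ contains no line, and claim 2 follows.

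If $g\in G$, then $\rho(g)$ commutes with $s_1$ and $s_2$. So it preserves $W'$ and is a scalar on $U$. Divide $\rho(g)$ by this scalar. It now fixes $\hat v_1$ and $\alpha_1$, and conjugates $\rho(s_p)$ to $\rho(s_{gp})$. By uniqueness of the scaling it sends $\hat v_p$ to $\hat v_{gp}$. Thus $\rho(g)L_\Delta=L_{g\Delta}\,g$. It follows that $\mu$ is $G$--invariant, and that $\rho=\rho_\mu$ in $\PGL(V)$.

The function $\mu$ depends only on the conjugacy class of $\rho$, and applying the construction to $\rho_\mu$ returns $\mu$. It depends analytically on the poles and fixed hyperplanes of finitely many reflections. In the other direction $\rho_\mu$ is a rational function of $\mu$. The theorem now follows from (\ref{convex}).
\end{proof}

\section{The Closing Equation}\label{closing}

Orient $\HH^2$ and number the edges at a vertex $p$ counterclockwise by $j\in\ZZ/8$. Let $\mu_j$ be the value of $\mu$ for crossing edge $j$ counterclockwise. Set
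$$t_j=\log\mu_j,\qquad r_j=\tanh(t_j/2)=\frac{\mu_j-1}{\mu_j+1}.$$
We call $t_j$ the {\em value} of the edge at $p$. The values of an edge at its two ends have opposite signs. An element of $G$ preserves values if it preserves orientation, and otherwise it changes their signs. In particular an edge along the mirror of a reflection in $G$ has value $0$.

The closing equation takes place in the plane $W\cap p^\perp$. It reads $D_0D_1\cdots D_7=1$, where $D_j$ is the symmetric matrix that fixes the line at angle $j\pi/4$ and multiplies its normal by $\mu_j$.

\begin{lemma}\label{local}
Under each hypothesis below, the closing equation is equivalent to the stated condition.
\begin{itemize}
\item[(1)] If $t_3=t_7=0$: \ $t_{j+4}=-t_j$ for all $j$, and $t_1(t_0+t_2)=0$.
\item[(2)] If $t_{j+4}=t_j$ for all $j$: \ every $t_j$ is zero.
\item[(3)] If $t_1=t_3=t_6=0$: \ $t_2=t_0+t_4=-t_5=-t_7$.
\item[(4)] If $t_{j+4}=-t_j$ for all $j$:
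\begin{equation}\label{quad}
r_1(r_0+r_2)=r_3(r_0-r_2).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We have $D_0=\diag(1,\mu_0)$ and $D_2=\diag(\mu_2,1)$. Put $\alpha=(\mu_1+1)/2$ and $\beta=(\mu_1-1)/2$ and $m=\mu_0\mu_2$. Then
$$D_1=\begin{pmatrix}\alpha&-\beta\\-\beta&\alpha\end{pmatrix},\qquad
E:=D_0D_1D_2=\begin{pmatrix}\alpha\mu_2&-\beta\\-\beta m&\alpha\mu_0\end{pmatrix}.$$

(1) Use primes for the same quantities formed from $\mu_j'=1/\mu_{j+4}$. The closing equation says $E$ is the transpose of $E'$, that is,
$$\alpha\mu_2=\alpha'\mu_2',\qquad\alpha\mu_0=\alpha'\mu_0',\qquad\beta=\beta'm',\qquad\beta'=\beta m.$$
If $\beta=0$ then $\beta'=0$ and $\alpha=\alpha'=1$, so $\mu_j'=\mu_j$. Otherwise $mm'=1$, and $\alpha^2m=\alpha'^2m'$ gives $\alpha'=\alpha m$. Then $1=\alpha'-\beta'=m(\alpha-\beta)=m$, and again $\mu_j'=\mu_j$. When $\mu_j'=\mu_j$ the four equations reduce to $\beta(m-1)=0$.

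(2) The matrix $ED_3$ has square $1$ and positive determinant, so $E=\pm D_3^{-1}$. The diagonal entries show the sign is positive. The matrix $D_3^{-1}$ is symmetric with equal diagonal entries, so $\mu_0=\mu_2$ and $\beta(m-1)=0$. If $\beta=0$ then $D_3^{-1}$ is the scalar $\mu_0$, and it has an eigenvalue $1$. If $m=1$ then $\mu_0=\mu_2=1$ and $D_1=D_3^{-1}$, and these two maps fix different lines. In both cases every $\mu_j$ is $1$.

(3) Here $D_0D_2D_4=\diag(\mu_2,\mu_0\mu_4)$. The matrix $D_5D_7$ has eigenvalues $\mu_5,\mu_7$, with eigenvectors at angle $\pi/4$ to the axes. These two matrices are inverse if and only if they are reciprocal scalars.

(4) The closing equation is $D_0D_1D_2D_3=D_3D_2D_1D_0$, which says this product is symmetric. Up to a positive scalar the product is
$$(1+r_0\sigma_0)(1+r_1\sigma_1)(1-r_2\sigma_0)(1-r_3\sigma_1),$$
where $\sigma_0,\sigma_1$ are anticommuting symmetric involutions. Its antisymmetric part is $(r_0r_1-r_0r_3+r_1r_2+r_2r_3)\sigma_0\sigma_1$.
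\end{proof}

When $t_{j+4}=-t_j$ we say the line through edge $j$ {\em passes straight} through the vertex. The bending is then the same on both halves of the line. Part (2) applies at every vertex that is fixed by a half-turn in $G$.

\section{Wiring}\label{wiring}

A {\em sector} is the disc in Figure \ref{sectorfig}, made from the nine equilateral triangles
$$oaa',\quad zaa',\quad zcc',\quad zac,\quad za'c',\quad acb,\quad a'c'b',\quad bcd,\quad b'c'd',$$
all with angles $\pi/4$. A {\em star} is the oriented disc obtained by gluing eight sectors cyclically around $o$, with the side $oa'b'$ of each glued to the side $oab$ of the next. The eight paths $oab$ are its {\em spokes}, numbered counterclockwise. Each spoke has an {\em end}, which consists of the two boundary edges that meet at $b$.

\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[scale=1.25]
\coordinate (o) at (0,0);
\coordinate (a) at (1,1);   \coordinate (A) at (-1,1);
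\coordinate (b) at (2,2);   \coordinate (B) at (-2,2);
\coordinate (z) at (0,1.6);
\coordinate (c) at (0.8,2.2); \coordinate (C) at (-0.8,2.2);
\coordinate (d) at (1.6,3);   \coordinate (D) at (-1.6,3);
\draw[very thick] (B)--(A)--(o)--(a)--(b);
\draw (a)--(A) (z)--(a) (z)--(A) (z)--(c) (z)--(C) (a)--(c) (A)--(C) (c)--(b) (C)--(B);
\draw[dashed] (b)--(d) (B)--(D);
\draw[double] (d)--(c)--(C)--(D);
\fill (z) circle (1.5pt);
\node[below] at (o) {$o$};
\node[below right] at (a) {$a$}; \node[below left] at (A) {$a'$};
\node[right] at (b) {$b$};       \node[left] at (B) {$b'$};
\node[below] at (z) {$z$};
\node[above left] at (c) {$c$};  \node[above right] at (C) {$c'$};
\node[above] at (d) {$d$};       \node[above] at (D) {$d'$};
\end{tikzpicture}
\end{center}
\caption{A sector. Spokes are thick, mirrors are doubled, and each dashed edge is half of an end.}\label{sectorfig}
\end{figure}

Take finitely many stars, and treat the end of each spoke in one of three ways.
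\begin{itemize}
\item It is {\em joined} to the end of another spoke, compatibly with orientations.
\item It is {\em folded}, by gluing its two edges to each other.
\item It is left {\em open}.
\end{itemize}
Declare all the remaining boundary edges to be mirrors. Call the result $\Sigma$, and assume it is connected.

The vertices $o$ and $a$ are interior, with eight triangles. Each $z$ is interior with four, so it is a cone point of order two. Each $c$ is on the boundary with four triangles. A vertex $b$ is interior with eight, interior with four, or on the boundary with four, according as the end is joined, folded or open. Each $d$ is a corner with angle $\pi/2$ or $\pi/4$. So $\Sigma$ is a closed hyperbolic orbifold whose triangulation lifts to a copy of $\Tcal$. Hence $\Sigma=\HH^2/G$ for a subgroup $G\le G_0$ of finite index.

For a spoke $e$ let $t_e$ be its value at $o$. For a sector $\sigma$ let $\ell_\sigma$ be the value at $a$ of its edge $aa'$.

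\begin{lemma}\label{stars}
The numbers $t_e$ and $\ell_\sigma$ identify $\Bend(G)$ with the set of solutions of the following conditions.
\begin{itemize}
\item[(1)] The closing equation holds at the center of each star.
\item[(2)] $t_{e'}=-t_e$ if $e$ is joined to $e'$, and $t_e=0$ if $e$ is folded.
\item[(3)] $t_e(\ell_\sigma-\ell_{\sigma'})=0$, where $\sigma,\sigma'$ are the two sectors containing $e$.
\end{itemize}
\end{lemma}

\begin{proof}
We go through the vertices other than $o$, working in $\HH^2$. Mirror edges have value $0$. The stabilizers of $z$ and $d$ contain half-turns. So by (\ref{local})(2) the closing equations there say exactly that all edges at $z$ and $d$ have value $0$.

At $c$ the edges $cc',cz,ca,cb,cd$ occur in this order. Number them $0,\dots,4$, reversing the orientation of $\HH^2$ if necessary. Edges $0$ and $4$ lie on a mirror, so $t_0=t_4=0$ and $t_{-j}=-t_j$. Also $t_1=0$. By (\ref{local})(1), with the indices shifted, the closing equation implies $t_5=-t_1=0$, so $t_3=0$. Conversely it holds if $t_3=0$. So it says exactly that $cb$ has value $0$, and puts no condition on $ca$.

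At $b$ every edge off the line of the spoke now has value $0$. The closing equation says this line passes straight. If the end is open, that is automatic by symmetry. If it is folded, the value must be $0$.

At $a$ the two edges $az$ are opposite each other and perpendicular to the spoke, and they have value $0$. By (\ref{local})(1) the closing equation says that the spoke and the other two lines pass straight, and that (3) holds. The other two lines continue the edge $aa'$ of each adjacent sector into the edge $ac$ or $a'c'$ of the other. So they determine the values of the edges $ac$ and $a'c'$, and impose nothing more.

Every edge value is now $0$, $\pm t_e$ or $\pm\ell_\sigma$. The conditions found at $b$ become (2).
\end{proof}

\begin{definition}
A {\em circuit} is a finite system of equations in real variables $T_1,\dots,T_m$, each of which is of one of two kinds:
\begin{itemize}
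\item[(A)] $T_l=T_i+T_j$;
\item[(Q)] equation (\ref{quad}), where each of $r_0,r_1,r_2,r_3$ is $\tanh(T/2)$ for one of the variables $T$.
\end{itemize}
Variables may be repeated. We assume the system does not split into two subsystems with disjoint variables. Its solution set is $\Sol$, and $\Sol^*\subset\Sol$ is the subset where no variable is zero.
\end{definition}

\begin{proposition}[circuits are realized]\label{circuit}
For every circuit there are a finite index subgroup $G\le G_0$, an integer $k$, and a continuous map $\pi:\Bend(G)\to\Sol$ such that $\pi^{-1}(\Sol^*)$ is isomorphic to $\Sol^*\times\RR^k$, with $\pi$ corresponding to the projection. Moreover the inclusion of $\Sol^*\times0$ extends to a continuous section of $\pi$ that sends $0$ to $\mu=1$.
\end{proposition}

\begin{proof}
A {\em copying star} is a star with spokes $1,3,4,6$ folded. By (\ref{local})(3) its closing equation is $t_0=t_2=-t_5=-t_7$. For each variable $T$ take a long chain of copying stars, with spoke $7$ of each joined to spoke $0$ of the next. The chain has one degree of freedom, which we call $T$. Its spokes $2$ and $5$ have values $T$ and $-T$. By joining one of these to a spoke of another star, we can {\em supply} that spoke with $-T$ or $T$.

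For each equation of kind (A) take a star with spokes $1,3,6$ folded. Supply spokes $0,4,2$ with $T_i,T_j,T_l$. By (\ref{local})(3) the closing equation says $T_l=T_i+T_j$, and that spokes $5$ and $7$ have value $-T_l$.

For each equation of kind (Q) take a star, and supply spokes $0,1,2,3$ with the four variables and spokes $4,5,6,7$ with their negatives. By (\ref{local})(4) the closing equation is the given equation.

Leave all other ends open. The orbifold is connected, and the solutions of (\ref{stars})(1) and (2) are exactly $\Sol$. This defines $\pi$. A folded spoke has value $0$, and every other spoke has value $\pm T$ for some variable $T$. So over $\Sol^*$ the conditions (\ref{stars})(3) define a fixed vector space of numbers $\ell_\sigma$, which is the factor $\RR^k$. The section is given by setting every $\ell_\sigma=0$.
\end{proof}

\section{Arithmetic}\label{arithmetic}

The first thing needed is a non-zero constant. For brevity write $Q(r_0,r_1,r_2,r_3)$ for equation (\ref{quad}).

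\begin{lemma}[a constant]\label{constant}
Set $a=\tanh(3\tau/2)$ and $b=\tanh(\tau/2)$. Then $Q(a,b,b,a)$ has exactly three solutions $\tau=0,\pm\tau_0$, where $\tau_0>0$. The number $\epsilon_0=\tanh(\tau_0/2)$ is algebraic, and $3<1/\epsilon_0<4$.
\end{lemma}

\begin{proof}
The equation is $a^2-2ab-b^2=0$. For $\tau\ne0$ the ratio $a/b=(3+b^2)/(1+3b^2)$ is positive, so the equation says it equals $1+\sqrt2$. This gives $b^2=(2-\sqrt2)/(2+3\sqrt2)$.
\end{proof}

The map $\varphi(x)=(x+1)/(x-1)$ is an involution of the interval $(1,\infty)$.

\begin{definition}
A {\em program} is a finite system in variables $x_1,\dots,x_m\in(1,\infty)$ that consists of equations $x_j=\varphi(x_i)$, equations $x_l=x_ix_j$, and inequalities $x_i<1/\epsilon_0$.
\end{definition}

\begin{lemma}[programs are universal]\label{program}
\mbox{}
\begin{itemize}
\item[(1)] Every basic set is isomorphic to an open and closed subset $Y$ of the solution set of a program, such that $Y$ lies in a compact subset of $(1,\infty)^m$.
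\item[(2)] Every germ of an algebraic set is isomorphic to a germ of the solution set of a program without inequalities.
\end{itemize}
\end{lemma}

\begin{proof}
We first express addition. For $x,y>1$ define
$$H(x,y)=\varphi(\varphi(x)\varphi(y))=\frac{xy+1}{x+y}.$$
The equations
$$w\cdot w=xy,\qquad z\cdot H(x,y)=w\cdot H(w,w)$$
have the unique solution $w=\sqrt{xy}$ and $z=(x+y)/2$ in $(1,\infty)$. So, with extra variables for the intermediate values, a program can form means. The equation $(c^2+c)/2=\varphi(c)$ has the unique solution $c=2$ in $(1,\infty)$. So a program can form the constant $2$, and hence sums.

An integer polynomial equation can be written $2+2f_+=2+2f_-$, where $f_\pm$ have non-negative integer coefficients. Both sides are built from $2$ and the variables by sums and products, and all intermediate values lie in $(1,\infty)$. To equate the two sides, use the same variable for both. Thus every such equation on $(1,\infty)^n$ is expressed by a program, in which the extra variables are uniquely determined analytic functions of the given ones.

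Next suppose the coefficients are real algebraic numbers. They lie in a field $\mathbb Q(\vartheta)$ with $\vartheta>2$. Introduce a variable for $\vartheta$, subject to its minimal polynomial, and clear denominators. The condition that this variable equals $\vartheta$ is open and closed. Translating a given point into $(1,\infty)^n$ now proves (2).

For (1), the map $x\mapsto(x,1)/\sqrt{1+|x|^2}$ takes a basic set isomorphically onto a bounded basic set. So, after a translation, we may assume $X=\{f_i=0,\ g_j>0\}$ lies in a compact subset of $(1,\infty)^n$. Rescale so that $g_j<1$ on $X$. Introduce variables $y_j$ with equations $y_j=1/\epsilon_0-g_j(x)$. Then $g_j>0$ is equivalent to $y_j<1/\epsilon_0$, and $2<y_j<4$ on $X$. Now express all the equations by a program as above. The extra variables are continuous functions on a compact set, with values in $(1,\infty)$. So $Y$ has the required property.
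\end{proof}

\begin{proof}[Proof of (\ref{main})]
Take the program and the set $Y$ given by (\ref{program})(1). We convert the program into a circuit.

Start with variables for $\tau,2\tau,3\tau$ and $\tau/2,\tau/4,\dots,\tau/2^N$, related by equations of kind (A), and impose the equation of (\ref{constant}). The condition $\tau=\tau_0$ is open and closed in the solution set, and we restrict to it. Then $\epsilon_0=\tanh(\tau/2)$ and $\epsilon=\tanh(\tau/2^{N+1})$ are available as arguments of $Q$. Choose $N$ so large that $\epsilon x_i<1$ and $\epsilon\varphi(x_i)<1$ on $Y$ for all $i$.

For each variable $x_i$ of the program take two circuit variables $T_i,T_i'$. Write $\tanh(T_i/2)=\epsilon x_i$ and $\tanh(T_i'/2)=\epsilon x_i'$, and impose
$$Q(\epsilon x_i,\epsilon,\epsilon,\epsilon x_i').$$
This says $x_i+1=x_i'(x_i-1)$. Therefore $x_i\ne1$ and $x_i'=\varphi(x_i)$. In particular the condition that all $x_i>1$ is open and closed, and we restrict to it. The equation
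$$Q(r,\epsilon,r',\epsilon x_i')$$
says $(x_i-1)(r+r')=(x_i+1)(r-r')$, which is $r=x_ir'$. Now translate the program as follows.
\begin{itemize}
\item For $x_j=\varphi(x_i)$ impose $Q(\epsilon x_i,\epsilon,\epsilon,\epsilon x_j)$.
\item For $x_l=x_ix_j$ impose $Q(\epsilon x_l,\epsilon,\epsilon x_j,\epsilon x_i')$.
\item For $x_i<1/\epsilon_0$ take a new variable $T$ and impose $Q(\tanh(T/2),\epsilon,\epsilon_0,\epsilon x_i')$. This says $\tanh(T/2)=\epsilon_0x_i$. It has a solution, necessarily unique, if and only if $x_i<1/\epsilon_0$.
\end{itemize}

The open and closed subset of $\Sol$ that we have selected is isomorphic to the set of solutions of the program with all $\epsilon x_i<1$ and $\epsilon\varphi(x_i)<1$. This contains $Y$ as an open and closed subset. All circuit variables are positive there, so $Y\subset\Sol^*$.

By (\ref{circuit}) the set $\pi^{-1}(Y)$ is open and closed in $\Bend(G)$, and it is isomorphic to $Y\times\RR^k\cong X\times\RR^k$. By (\ref{param}) $\Bend(G)$ is isomorphic to $\Def(M_G)$.
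\end{proof}

\begin{proof}[Proof of (\ref{sing})]
Use the program of (\ref{program})(2), and let $y$ be the solution that corresponds to $x$. Form a circuit as in the previous proof, but omit $\tau$ and its multiples, and let $\epsilon=\tanh(T_0/2)$ for a new variable $T_0$. The open subset of $\Sol$ where $\epsilon>0$ and all $x_i>1$ lies in $\Sol^*$. It is isomorphic to the set of pairs consisting of $\epsilon\in(0,1)$ and a solution of the program with all $\epsilon x_i<1$ and $\epsilon\varphi(x_i)<1$.

For small $\epsilon>0$, the germ of $\Sol$ at $(\epsilon,y)$ is therefore the product of $(X,x)$ and a line. As $\epsilon\to0$ every circuit variable tends to $0$. Apply the section in (\ref{circuit}) to this path, and use (\ref{param}).
\end{proof}

\section{Manifolds}\label{manifolds}

A finite cover of $M_G$ may have more deformations than $M_G$ does. So instead of passing to a cover, we let the torsion act freely on a surface.

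\begin{proposition}\label{join}
Suppose $M$ is a closed hyperbolic $4$--orbifold. Then there are a closed properly convex $7$--manifold $N$ and an integer $l$ such that $\Def(M)\times\RR^l$ is homeomorphic to an open and closed subset of $\Def(N)$.
\end{proposition}

\begin{proof}
Let $\Gamma=\pi_1M$, and let $\Gamma_1$ be a torsion-free normal subgroup of finite index. Choose a closed orientable surface $S$ of genus at least $2$ such that $\Lambda=\pi_1S$ surjects onto $\Gamma/\Gamma_1$, and let $\Lambda_1$ be the kernel. Let $\Pi\le\Gamma\times\Lambda$ consist of the pairs with the same image in $\Gamma/\Gamma_1$. It has finite index and surjects onto both factors. It is torsion-free, because an element of finite order has trivial second coordinate, and so lies in $\Gamma_1$. Set $\Theta=\Pi\times\ZZ$, and let $\zeta$ generate the last factor.

Suppose $[\rho_1]\in\Def(M)$ and $[\rho_2]\in\Def(S)$. Lift them to $\SL_\pm$ so that they preserve cones $C_1\subset\RR^5$ and $C_2\subset\RR^3$ over the domains $\Omega_1$ and $\Omega_2$. Given $\chi\in\Hom(\Theta,\RR)$ with $\chi(\zeta)>0$, define
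$$\rho=e^{3\chi}\rho_1\oplus e^{-5\chi}\rho_2:\Theta\longrightarrow\SL_\pm(8,\RR).$$
This preserves the properly convex cone $C_1\oplus C_2$. Using the characteristic hypersurface of each $C_i$ (see \cite[\S4]{CLT}), the projectivization of this cone is identified with $\Omega_1\times\Omega_2\times\RR$. The group $\Theta$ acts on the last factor by the translations $8\chi$. The subgroup $\Pi$ acts properly and cocompactly on $\Omega_1\times\Omega_2$, and $\zeta$ acts only on $\RR$. So $\rho$ is faithful and divides the projectivized cone. The quotient is a closed manifold, since $\Theta$ is torsion-free. Let $N$ be one of these quotients.

Let $\Jcal$ be the set of all conjugates of these representations. The two summands are the eigenspaces of $\rho(\zeta)$. So $[\rho_1]$, $[\rho_2]$ and $\chi$ are determined continuously by $\rho$. By Goldman \cite{Gol} $\Def(S)$ is a cell, and the set of $\chi$ is an open half-space. Hence the image of $\Jcal$ in $\Def(N)$ is homeomorphic to $\Def(M)\times\RR^l$. Since $\SL_\pm\to\PGL$ is a finite covering, we may work with lifts to show it is open and closed.

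{\bf Open.} Suppose $\rho'$ is close to $\rho\in\Jcal$. Then $\rho'(\zeta)$ has spectral subspaces $V_1',V_2'$ close to the eigenspaces of $\rho(\zeta)$. They are preserved by $\Theta$ because $\zeta$ is central.

The domain $\Omega_1$ is strictly convex, so $\rho_1(\Gamma_1)$ is irreducible, by Vey \cite{Vey}. It is absolutely irreducible because the dimension is odd. This is an open condition, so $\Gamma_1$ is absolutely irreducible on $V_1'$. Therefore $\Lambda_1\times\ZZ$, which commutes with $\Gamma_1$, acts on $V_1'$ by scalars. They are positive by continuity. After dividing by the fifth root of $|\det|$, the action on $V_1'$ factors through $\Theta/(\Lambda_1\times\ZZ)=\Gamma$ and is close to $\rho_1$. By Koszul's theorem it gives a point of $\Def(M)$. The same argument applies to $V_2'$, so $\rho'\in\Jcal$.

{\bf Closed.} Suppose a sequence in $\Jcal$ converges to $\rho$, and $[\rho]\in\Def(N)$. Then
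$$(\rho(\zeta)-e^{3a})(\rho(\zeta)-e^{-5a})=0$$
where $a\ge0$ is the limit of the numbers $\chi(\zeta)$. If $a=0$, then $\rho(\zeta)=1+A$ with $A^2=0$, and $A\ne0$ by faithfulness. The orbits $\xi+2jA\xi$ of $\zeta^2$ lie on lines, which is impossible in a properly convex cone. So $a>0$. Hence the two eigenspaces converge, and so do the representations on them. By Benoist's closedness theorem \cite{BenIII} the limits give points of $\Def(M)$ and $\Def(S)$. Thus $\rho\in\Jcal$.
\end{proof}

\begin{proof}[Proof of (\ref{mfd})]
This follows from (\ref{main}) and (\ref{join}).
\end{proof}

\begin{proof}[Proof of (\ref{homotopy})]
Embed the complex in an open ball of integer radius in some $\RR^m$. It has a smooth compact regular neighborhood in the ball, of the form $\{g_0\ge0\}$, where $g_0$ is smooth and $0$ is a regular value. Let $g$ be a rational polynomial that is $C^1$--close to $g_0$ on the closed ball. The part of the open ball where $g>0$ is a basic set, and it is diffeomorphic to the interior of the neighborhood. Apply (\ref{main}) and (\ref{mfd}) to this set.
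\end{proof}

\end{document}
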